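\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Specan}{Specan}
\DeclareMathOperator{\Projan}{Projan}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\HH}{H}

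\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Algebraization of Analytic Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\cX$ be a complex analytic stack. When is there an algebraic stack $X$ with $X^{\an} \simeq \cX$? The corresponding question for morphisms was treated by Lurie \cite{Lurie}. He calls an algebraic stack {\it geometric} if it is quasi-compact and has affine diagonal, and he uses Tannaka duality to show that every analytic map from a proper Deligne-Mumford stack to a geometric stack of finite type is algebraic. Results of this kind show that algebraizations are unique. This paper is about their existence.

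If $\cX$ is a compact complex space, the answer is a theorem of Artin \cite[Theorem 7.3]{Artin}: $\cX$ comes from a proper algebraic space if and only if it is {\it Moishezon}, meaning that each irreducible component has as many algebraically independent meromorphic functions as its dimension.

If $\cX$ is a proper Deligne-Mumford stack, it has a compact coarse moduli space $\cM$. In 1999, To\"en asked whether $\cX$ must be algebraic when $\cM$ is \cite[Chapter 5]{Toen}. He showed that some modification of $\cX$ is algebraic, and proposed to finish the argument by adapting Artin's methods to stacks. Hall \cite{Hall} later algebraized the analytic modular compactifications of the moduli of curves, and Porta \cite{Porta} reduced the algebraization of a proper derived analytic space to that of its truncation. To our knowledge, To\"en's question has remained open.

If the stabilizers of $\cX$ have positive dimension, the natural substitute for properness is the existence of a compact {\it good moduli space} $\pi: \cX \rightarrow \cM$. This means that $\pi$ is locally of the form $[W/G] \rightarrow W \git G$, with $G$ reductive (Definition \ref{gms}). For global quotients of reduced spaces with $\cM$ projective, an algebraization theorem was proved by Greb \cite{Greb}. In general, however, even projectivity of $\cM$ is not enough: most $\C^{\times}$-gerbes on a projective K3 surface are not algebraic. Our main result says that tori in the generic stabilizers are the only source of difficulty.

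\begin{theorem}\label{main}
Let $\cX$ be a complex analytic stack with a compact good moduli space $\pi: \cX \rightarrow \cM$. Then $\cX$ is the analytification of a geometric stack $X$ of finite type over $\C$ if and only if the following conditions hold:
\begin{itemize}
\item[$(a)$] The space $\cM$ is Moishezon.
\item[$(b)$] There exist a coherent sheaf $F$ on $\cX$, and a set of points $x$ of $\cX$ with dense image in $\cM$, at which no nontrivial normal torus of $\Aut(x)$ acts trivially on the fiber $F(x)$.
\end{itemize}
In this case $X$ is unique, and it has a proper good moduli space with analytification $\cM$.
\end{theorem}

We do not assume that $\cX$ is reduced, that $\cM$ is projective, or that $\cX$ has any nontrivial vector bundles. Condition $(b)$ holds with $F=0$ if the stabilizers are generically finite, semisimple, or unipotent, whatever they may be at special points. In particular, To\"en's question has an affirmative answer:

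\begin{corollary}\label{dm}
Analytification is an equivalence from the $2$-category of proper Deligne-Mumford stacks over $\C$ to the $2$-category of proper analytic Deligne-Mumford stacks with Moishezon coarse moduli space.
\end{corollary}

At the opposite extreme, we may apply Theorem \ref{main} to $\C^{\times}$-gerbes. For a proper scheme $M$, the torsion subgroups of the two groups below are known to agree \cite[Proposition 1.3]{Schroer}. When $M$ is singular the \'etale group need not be torsion, and we determine all of it:

\begin{corollary}\label{gerbes}
Let $M$ be a proper algebraic space over $\C$, and let $\widetilde{M} \rightarrow M_{\mathrm{red}}$ be a resolution of singularities with $\widetilde{M}$ projective. Then the map
$$ \HH^2_{\text{\rm \'et}}(M, \Gm) \rightarrow \HH^2(M^{\an}, \cO^{\times})$$
is injective, and its image consists of the classes which become torsion on $\widetilde{M}^{\an}$.
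\end{corollary}

Our approach is Tannakian, in the spirit of \cite{Lurie}, and requires no contraction theorem for stacks. We first show that, when $\cM$ is algebraic, $\cX$ is algebraic exactly when it has enough coherent sheaves (Theorem \ref{enough}). In that case a groupoid presentation of $X$ can be extracted from the tensor category $\Coh_{\cX}$. The real problem is to construct sheaves, since a coherent analytic sheaf on an open set usually does not extend. We do this by Noetherian induction, applying Theorem \ref{enough} in both directions. The induction has three ingredients: extensions between global sheaves can be globalized (\S \ref{interlude}); an integral stack is controlled by the infinitesimal neighborhoods of any closed substack which surjects onto $\cM$ (\S \ref{thick}); and finite generic stabilizers can be detected using branched coverings (\S \ref{finite}).

\section{Notation}

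Complex spaces are Hausdorff but need not be reduced. An {\it analytic stack} is a stack on the category of complex spaces which has a smooth atlas. Algebraic spaces and stacks are of finite type over $\C$. Reductive groups need not be connected, representations are finite dimensional, and a sum indexed by representations runs over the irreducible ones.

Closed substacks are defined by coherent ideals. We call a closed substack {\it strict} if its ideal is nonzero. If $F$ is a coherent sheaf, then $F^{\vee} = \sHom(F, \cO)$, and $F(x)$ denotes the fiber at $x$, a representation of $\Aut(x)$. A vector bundle is {\it faithful} if all of its fibers are faithful representations.

For a closed point $v$ of a scheme $V$, the map $\cO_{V,v} \rightarrow \cO_{V^{\an},v}$ is faithfully flat and factors through the Henselization. Thus vanishing of a coherent sheaf, and smoothness or invertibility of a morphism, can be tested after analytification. We use GAGA for proper algebraic spaces freely: analytification is fully faithful on such spaces $M$, and $\Coh_M \rightarrow \Coh_{M^{\an}}$ is an equivalence preserving cohomology (see \cite{Artin}, \cite{Toen}, \cite{PY}). If $\cX$ lies over $M^{\an}$ and $V \rightarrow M$ is \'etale, we write $\cX_V = \cX \times_{M^{\an}} V^{\an}$. Every base change of $\pi$ is again denoted by $\pi$.

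\section{Analytic Good Moduli Spaces}

Let $L$ be a representation of a reductive group $G$, and let $p: L \rightarrow L \git G$ be the analytification of the affine quotient map. We need three facts of holomorphic invariant theory (see \cite{Snow}, \cite{Roberts}, \cite{Neeman}):
\begin{itemize}
\item[(Q1)] For $D \subseteq L \git G$ open, $F \mapsto (p_{\ast} F)^G$ is an exact functor from equivariant coherent sheaves on $p^{-1}D$ to coherent sheaves on $D$.
\item[(Q2)] For a representation $\rho$, the sheaf $(p_{\ast}(\cO \otimes \rho))^G$ is the analytification of the $\C[L]^G$-module $(\C[L] \otimes \rho)^G$.
\item[(Q3)] Every $G$-stable open neighborhood of $0$ contains the inverse image of a neighborhood of $p(0)$.
\end{itemize}
If $W \subseteq p^{-1}D$ is a $G$-stable closed subspace, let $W \git G \subseteq D$ be the closed subspace with structure sheaf $(p_{\ast} \cO_W)^G$.

\begin{definition}\label{gms}
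A map $\pi: \cX \rightarrow \cM$ from an analytic stack to a complex space is a {\it good moduli space} if each $s \in \cM$ has an open neighborhood $\Omega$ over which $\pi$ is isomorphic to a map $[W/G] \rightarrow W \git G$ as above, where $0 \in W$ and $s$ corresponds to $p(0)$. We call this a {\it chart at $s$}.
\end{definition}

By (Q3), the origin lies in the closure of every orbit over $s$. It therefore defines the unique closed point $x_s$ of $\cX$ over $s$, and $G = \Aut(x_s)$.

\begin{example}\label{dmchart}
The coarse moduli space of a separated analytic Deligne-Mumford stack is a good moduli space. Indeed, such a stack is locally a quotient by a finite group with a fixed point, and one embeds a neighborhood of that point equivariantly in its tangent space. If a reductive group $G$ acts on a reduced Stein space $Z$, then $[Z/G] \rightarrow Z \git G$ is a good moduli space by the slice theorem of \cite{Snow}.
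\end{example}

\begin{example}\label{algchart}
Let $X$ be a geometric stack and $\pi: X \rightarrow M$ a good moduli space in the sense of Alper \cite{Alper}. By \cite[Theorem 4.12]{AHR}, each closed point $s \in M$ has an affine \'etale neighborhood $V$ with $X_V \simeq [\Spec R/G]$ and $\cO(V) = R^G$, where $G$ is reductive and fixes a point over $s$. Embed $\Spec R$ in a representation $L$ so that this point goes to $0$. Every finitely generated equivariant $R$-module is the cokernel of a map between modules of the form $\C[L] \otimes \rho$. So (Q1) and (Q2) show that $X^{\an} \rightarrow M^{\an}$ is a good moduli space, and that $\pi_{\ast}$ commutes with analytification of coherent sheaves.
\end{example}

For the rest of this section, fix a good moduli space $\pi: \cX \rightarrow \cM$. Then $\pi_{\ast} \cO_{\cX} = \cO_{\cM}$, and $\pi_{\ast}$ is an exact functor between categories of coherent sheaves. For $s \in \cM$, put
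$$ A_s = \cO_{\cM,s}, \qquad \cC_s = \varinjlim_{\Omega \ni s} \Coh_{\pi^{-1} \Omega}.$$
We write $F_s \in \cC_s$ for the germ of a coherent sheaf $F$. The category $\cC_s$ has an algebraic description.

\begin{lemma}\label{local}
Fix a chart $[W/G]$ at $s$.
\begin{enumerate}
\item The objects $\cO \otimes \rho$ of $\cC_s$ are projective. Every $F \in \cC_s$ is a quotient of $\cO \otimes F(x_s)$, and is isomorphic to it if $F$ is a vector bundle.
\item The ring $B = \bigoplus_{\rho} \rho^{\vee} \otimes \pi_{\ast}(\cO \otimes \rho)_s$ of germs of $G$-finite functions on $W$ is a finitely generated algebra over $B^G = A_s$. As an abelian tensor category, $\cC_s$ is equivalent to the category of finitely generated $G$-equivariant $B$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\Hom(\cO \otimes \rho, F) = \pi_{\ast}(F \otimes \rho^{\vee})_s$ is exact in $F$. Hence the identity of $F(x_s)$ lifts to a map $\cO \otimes F(x_s) \rightarrow F$. It is surjective near $0 \in W$, and so over a neighborhood of $s$ by (Q3). If $F$ is a vector bundle, the same reasoning shows that it is invertible.

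By (Q1) and (Q2), $B$ is a quotient of $A_s \otimes_{\C[L]^G} \C[L]$. The functor $F \mapsto \bigoplus_{\rho} \rho^{\vee} \otimes \pi_{\ast}(F \otimes \rho)_s$ is exact, takes $\cO \otimes \rho$ to $B \otimes \rho$, and is fully faithful on these objects. They are projective generators on both sides, so the functor is an equivalence. Compatibility with tensor products can be checked on the same generators.
\end{proof}

\begin{remark}\label{acc}
If $\cY \subseteq \cX$ is the closed substack with ideal $I$, then $\pi_{\ast} I$ defines a closed subspace of $\cM$ supported on $\pi(\cY)$. This is a good moduli space for $\cY$, and its charts are obtained by restricting those of $\cX$.

An increasing chain of coherent ideals on a chart $W$ is stationary on some neighborhood of $0$. If the ideals are $G$-stable, the chain is stationary over a neighborhood of $s$, by (Q3). Consequently, when $\cM$ is compact, we may use Noetherian induction on the closed substacks of $\cX$.
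\end{remark}

\begin{remark}\label{integral}
Suppose $\cM$ is compact. We call $\cX$ {\it integral} if it is nonempty and the product of two nonzero coherent ideals is nonzero. In this case $\cX$ is reduced, and $\cM$ is reduced and irreducible. A nonzero ideal has zero annihilator, so every strict closed substack is nowhere dense. The points at which $\pi$ is not smooth form a closed analytic substack, which is strict by generic smoothness. Thus $\pi$ is flat on a dense open subset of the reduced stack $\cX$. It follows that every nonzerodivisor of $A_s$ acts injectively on every vector bundle in $\cC_s$.
\end{remark}

Let $\cE_0, \ldots, \cE_k$ be vector bundles of rank $r$ on $\cX$, and let $\cU$ be the product over $\cX$ of their frame bundles. This is a torsor for $\Gamma = \GL_r^{k+1}$, so each representation $\sigma$ of $\Gamma$ gives a vector bundle $\sigma(\cU)$ on $\cX$. The $\Gamma$-finite functions on $\cU$ form a sheaf of $\cO_{\cM}$-algebras
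$$ \cB(\cU) = \bigoplus_{\sigma} \sigma^{\vee} \otimes \pi_{\ast} \sigma(\cU).$$

\begin{lemma}\label{frame}
If $\cE_0$ is faithful, then $\cB(\cU)$ is locally of finite presentation and $\cU \simeq \Specan \cB(\cU)$.
\end{lemma}

\begin{proof}
By Lemma \ref{local}, we may work in a chart where $\cU = (W \times \Gamma)/G$ for an injective homomorphism $G \rightarrow \Gamma$. The quotient $Z = (L \times \Gamma)/G$ is an affine variety, with coordinate ring $R = (\C[L] \otimes \C[\Gamma])^G$. If $W = p^{-1}D$, then $\cU$ is the inverse image of $D$ in $Z^{\an}$, and $\cB(\cU) = \cO_D \otimes_{\C[L]^G} R$ by (Q2). This proves the lemma in that case.

In general we may shrink $D$ so that the ideal of $W$ is the image of a map $\cO \otimes \rho \rightarrow \cO$. Then $\cU$ is cut out of the preceding space by the image of the vector bundle on $Z$ associated to $\rho$. This bundle is generated by its algebraic sections, which form the finite $R$-module $(\C[L] \otimes \rho \otimes \C[\Gamma])^G$. By (Q1) and (Q2), the image of the same module generates the kernel of the surjection $\cO_D \otimes_{\C[L]^G} R \rightarrow \cB(\cU)$.
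\end{proof}

\section{Stacks with Enough Coherent Sheaves}

From now until \S \ref{final}, $M$ is a proper algebraic space and $\pi: \cX \rightarrow \cM = M^{\an}$ is a good moduli space. We say that $\cX$ is {\it algebraic} if $\pi$ is the analytification of a good moduli space $X \rightarrow M$ with $X$ geometric. By GAGA, the good moduli space of a closed substack of $\cX$ comes from a closed subspace of $M$, so our discussion applies to closed substacks as well.

\begin{definition}
An object of $\cC_s$ is {\it global} if it is isomorphic to the germ of a coherent sheaf on $\cX$. We say that $\cX$ has {\it enough coherent sheaves} if, for each $s \in \cM$, every object of $\cC_s$ is a quotient of a global object.
\end{definition}

By Lemma \ref{local}, it suffices to check this for the vector bundles in $\cC_s$, and these are then direct summands of global objects. The global sheaves are not required to be locally free, so this condition should not be confused with the resolution property.

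\begin{theorem}\label{enough}
The stack $\cX$ is algebraic if and only if it has enough coherent sheaves.
\end{theorem}

We prove the two implications in the next two sections. Both use the following notation: for $F, F' \in \Coh_{\cX}$, we let $[F,F']$ be the coherent sheaf on $M$ whose analytification is $\pi_{\ast} \sHom(F,F')$.

\section{The Proof that the Condition is Necessary}

Suppose that $\cX = X^{\an}$ is algebraic. Fix $s$, and choose $X_V = [\Spec R/G]$ as in Example \ref{algchart}. The map $u: X_V \rightarrow X$ is affine, so $u^{\ast} u_{\ast} (\cO \otimes \rho) \rightarrow \cO \otimes \rho$ is surjective. By \cite[Lemma 3.9]{Lurie}, $u_{\ast}(\cO \otimes \rho)$ is the union of its coherent subsheaves, so one of them already surjects onto $\cO \otimes \rho$ after pullback. Therefore every object of $\cC_s$ is a quotient of $F^{\an}_s$ for some $F \in \Coh_X$. This proves the ``only if'' part of Theorem \ref{enough}.

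The same observation gives the following comparison results, which we record for later use. Compare \cite{Neeman} for quotient varieties and \cite{GZB} for a formal analogue.

\begin{lemma}\label{gaga}
Let $X$ be a geometric stack with a proper good moduli space $M$.
\begin{enumerate}
\item The functor $\Coh_X \rightarrow \Coh_{X^{\an}}$ is an equivalence.
\item For any geometric stack $Y$, the functor $\Hom_{\C}(X,Y) \rightarrow \Hom(X^{\an}, Y^{\an})$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sHom$ and $\pi_{\ast}$ commute with analytification, GAGA on $M$ shows that the functor in $(1)$ is fully faithful. Let $F'$ be a coherent analytic sheaf. By the preceding observation and the compactness of $M^{\an}$, there is a single $F \in \Coh_X$ such that $F'_s$ is a quotient of $F^{\an}_s$ for all $s$. The evaluation map
$$ (\pi^{\ast} [F^{\an}, F'] \otimes F)^{\an} \rightarrow F'$$
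is then surjective. Repeating this for the kernel, we see that $F'$ is the cokernel of a map between algebraic sheaves. This proves $(1)$.

Let $\mathcal{G}$ be the groupoid of right exact $\C$-linear tensor functors $\Coh_Y \rightarrow \Coh_{X^{\an}}$, and consider
$$ \Hom_{\C}(X,Y) \rightarrow \Hom(X^{\an},Y^{\an}) \rightarrow \mathcal{G}.$$
The second functor is fully faithful, by \cite[Corollary 10.1]{Lurie} and descent along an atlas of $X^{\an}$. By \cite[Theorem 1.1]{HR}, maps from an excellent stack to a Noetherian stack with affine stabilizers are the same as right exact tensor functors on coherent sheaves. Together with $(1)$, this shows that the composite is an equivalence, and $(2)$ follows.
\end{proof}

\section{The Proof that the Condition is Sufficient}

We will obtain an algebraic atlas from the frame bundle of a faithful vector bundle, a construction familiar from \cite{Totaro}. Such a bundle can be expected only \'etale locally on $M$, where GAGA is unavailable. We therefore begin by localizing the category $\Coh_{\cX}$ algebraically.

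Let $V \rightarrow M$ be \'etale, with $V$ affine. Define a category $\cC(V)$ whose objects are pairs $(F,e)$, where $F \in \Coh_{\cX}$ and $e \in \Gamma(V, [F,F])$ is idempotent. The morphisms from $(F,e)$ to $(F',e')$ are the elements of $e' \, \Gamma(V, [F,F']) \, e$. We abbreviate $(F,1)$ to $F$. This category is additive and idempotent complete. By GAGA on $M$, it inherits tensor products and internal Hom objects from $\Coh_{\cX}$, compatibly with change of $V$.

For $E = (F,e)$, let $E^{\an}$ be the image of $e$ acting on the pullback of $F$ to $\cX_V$. This construction preserves tensor products and internal Hom objects. By definition, $\Hom(E,E')$ is a finite $\cO(V)$-module and
\begin{equation}\label{hom}
\Hom(E,E')^{\an} = \pi_{\ast} \sHom(E^{\an}, {E'}^{\an}).
\end{equation}
In particular, $E \mapsto E^{\an}$ is faithful and reflects isomorphisms.

Suppose that $E^{\an}$ is a vector bundle of rank $r$. Then $E^{\vee} \otimes E \rightarrow \sHom(E,E)$ is invertible, so the evaluation and coevaluation maps of $E^{\an}$ come from $\cC(V)$. By the first fundamental theorem of invariant theory, these maps and the permutations generate all morphisms between tensor products of copies of the standard representation of $\GL_r$ and its dual. Every representation is a summand of a sum of such products. Hence the tensor functor $\sigma \mapsto \sigma(E^{\an})$ lifts to a tensor functor $\sigma \mapsto \sigma(E)$ with values in $\cC(V)$.

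Given objects $E_0, \ldots, E_k$ of this kind, we may therefore form the $\cO(V)$-algebra
$$ B(E_0, \ldots, E_k) = \bigoplus_{\sigma_0, \ldots, \sigma_k} (\sigma_0 \otimes \cdots \otimes \sigma_k)^{\vee} \otimes \Hom(\cO, \sigma_0(E_0) \otimes \cdots \otimes \sigma_k(E_k)),$$
whose multiplication is induced by that of $\C[\GL_r] = \bigoplus \sigma^{\vee} \otimes \sigma$. By (\ref{hom}), its analytification is $\cB(\cU)$, where $\cU$ is the product of the frame bundles of the $E_i^{\an}$.

\begin{lemma}\label{fg}
The algebra $B(E_0, \ldots, E_k)$ is finitely generated.
\end{lemma}

\begin{proof}
Write $E_i = (F_i,e_i)$ and $F' = \bigoplus_i (F_i \oplus F_i^{\vee})^{r}$. The ring $\C[\GL_r]$ is generated by the entries of a matrix and of its inverse. Since representations of $\GL_r$ are semisimple and $E_i$ is a summand of $F_i$, it follows that $B(E_0, \ldots, E_k)$ is a quotient of the ring of sections over $V$ of
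$$ S = \bigoplus_{d \geq 0} [\cO, \Sym^d F'].$$
In a chart on which $F'$ is a quotient of $\cO \otimes \rho$, the graded algebra $S^{\an}$ is a quotient of $\cO_D \otimes_{\C[L]^G} (\C[L] \otimes \Sym \rho)^G$. By Hilbert's theorem, it is generated there in bounded degree. Finitely many charts cover $\cM$, so $S$ is generated in bounded degree on $M$.
\end{proof}

We next isolate a criterion which will be used again in \S \ref{thick}. Let $V \rightarrow M$ be an \'etale surjection with $V$ affine, and let $\cE$ be a faithful vector bundle of rank $r$ on $\cX_V$. Let $V_k$ be the $(k+1)$-fold fiber power of $V$ over $M$; it is affine because $M$ is separated. The frame bundle $\cU_0$ of $\cE$ is a smooth atlas of $\cX$. Its $(k+1)$-fold fiber power $\cU_k$ over $\cX$ is the product of the frame bundles of the $k+1$ pullbacks of $\cE$ to $\cX_{V_k}$. The sheaves $\cB(\cU_k)$ form a cosimplicial algebra on $V_{\bullet}^{\an}$.

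\begin{lemma}\label{recognize}
Suppose that $\cB(\cU_{\bullet})$ is the analytification of a cosimplicial $\cO(V_{\bullet})$-algebra $B_{\bullet}$, that each $B_k$ is finitely generated, and that the action of $\GL_r^{k+1}$ on $\cB(\cU_k)$ comes from an algebraic action on $B_k$. Then $\cX$ is algebraic.
\end{lemma}

\begin{proof}
Put $U_k = \Spec B_k$. By Lemma \ref{frame}, $U_{\bullet}^{\an} \simeq \cU_{\bullet}$. Analytification preserves fiber products and detects isomorphisms and smoothness, so $U_{\bullet}$ is the nerve of a smooth groupoid of affine schemes over $M$. The quotient $X$ is geometric, and $X^{\an} \simeq \cX$.

The map $U_0 \rightarrow X_V$ is a smooth atlas, with groupoid $U_1 \times_{V_1} V$. Translating the identity section by the second factor of $\GL_r^2$ gives a map $\GL_r \times U_0 \rightarrow U_1 \times_{V_1} V$. This is an isomorphism of groupoids, since its analytification is. Thus $X_V \simeq [\Spec B_0/\GL_r]$. Since $B_0^{\GL_r} = \cO(V)$, the map $X \rightarrow M$ is a good moduli space.
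\end{proof}

Now suppose that $\cX$ has enough coherent sheaves. In any chart, a faithful representation $\rho$ gives a faithful vector bundle $\cO \otimes \rho$, which is a summand of a global sheaf near the center of the chart. By compactness there is a single $F \in \Coh_{\cX}$ such that {\it every} germ $F_s$ has a faithful vector bundle as a summand.

Fix $s$, and let $e$ be an idempotent of $F_s$ whose image $P$ is such a summand. Let $A^h$ be the Henselian local ring of $M$ at $s$, with maximal ideal $\mathfrak{m}$, and let $\Lambda$ be the finite $A^h$-algebra determined by $[F,F]$. Then $e \in \Lambda \otimes_{A^h} A_s$. Its image in $\Lambda/\mathfrak{m}\Lambda$ lifts to an idempotent $e' \in \Lambda$, by Hensel's lemma applied to the commutative subalgebra generated by any lift. The element $ee' + (1-e)(1-e')$ is invertible and conjugates $e'$ to $e$. Spreading out $e'$, we obtain an affine \'etale neighborhood $(V,v)$ of $s$ and an object $E = (F,e')$ of $\cC(V)$ with $E^{\an}_v \simeq P$.

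We claim that $E^{\an}$ is a faithful vector bundle after $V$ is replaced by a {\it Zariski} neighborhood of $v$. By (\ref{hom}), the map $\Hom(\cO, E^{\vee} \otimes E) \rightarrow \Hom(E,E)$ is surjective at $v$. After shrinking $V$ its image contains the identity, so that $E^{\an}$ is locally free.

Since $P$ is faithful, every representation of $\Aut(x_s)$ is a summand of a sum of tensor products of copies of $P(x_s)$ and its dual. By Lemma \ref{local} and (\ref{hom}), we can find a morphism $\phi: T \rightarrow F$ in $\cC(V)$ which is surjective at $v$, where $T$ is a finite sum of tensor products of copies of $E$ and $E^{\vee}$. Let $Q$ be the cokernel of $\phi^{\an}$. Then $\pi_{\ast}(F^{\vee} \otimes Q)$ is the analytification of the cokernel of
$$ \Hom(\cO, F^{\vee} \otimes T) \rightarrow \Hom(\cO, F^{\vee} \otimes F).$$
It vanishes at $v$, so we may shrink $V$ until it is zero. Let $v'$ be any point of $V^{\an}$, and let $P'$ be a faithful vector bundle which is a summand of $F_{v'}$. Then $\Hom(P', Q_{v'}) = \pi_{\ast}({P'}^{\vee} \otimes Q)_{v'} = 0$. Hence $P'$ lies in the image of $\phi^{\an}$, and is a quotient of $T^{\an}_{v'}$. It follows that $E^{\an}_{v'}$ is faithful, which proves the claim.

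Finitely many such $V$ cover $M$. Take their disjoint union, and add trivial bundles to make the rank constant. We obtain an affine \'etale cover $V \rightarrow M$ and an object $E \in \cC(V)$ such that $\cE = E^{\an}$ is a faithful vector bundle. Let $E_0, \ldots, E_k \in \cC(V_k)$ be the pullbacks of $E$, and put $B_k = B(E_0, \ldots, E_k)$. The unit and multiplication of $\C[\GL_r]$ induce coface and codegeneracy maps, which analytify to those of $\cB(\cU_{\bullet})$. Lemmas \ref{fg} and \ref{recognize} now show that $\cX$ is algebraic. This completes the proof of Theorem \ref{enough}.

\section{Interlude}\label{interlude}

We turn to the construction of global sheaves. The lemmas of this section rest on the fact that the local extensions between two global sheaves are parametrized by an algebraic sheaf on $M$.

\begin{lemma}\label{ext}
Let $0 \rightarrow N' \rightarrow N \rightarrow N'' \rightarrow 0$ be exact in $\cC_s$. Suppose that $N'$ is a summand of a global object and that $N''$ is a quotient of a global object. Then $N$ is a quotient of a global object.
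\end{lemma}

\begin{proof}
After pulling back the extension and adding a complement to $N'$, we may assume that $N'' = F_s$ and $N' = F'_s$ with $F, F' \in \Coh_{\cX}$. Let $\xi \in \Ext^1(F_s,F'_s)$ be its class.

For $H \in \Coh_{\cX}$, consider the sheaf on $\cM$ associated to $\Omega \mapsto \Ext^1_{\pi^{-1}\Omega}(F,H)$. Locally we can write $F = P/K$ with $P$ a vector bundle, and then this sheaf is the cokernel of $\pi_{\ast}\sHom(P,H) \rightarrow \pi_{\ast}\sHom(K,H)$. It is therefore the analytification of a coherent sheaf $E^1(H)$ on $M$. Put $E^0(H) = [F,H]$. The local extensions which represent a given global section of $E^1(H)$ form a gerbe on $\cM$ banded by $E^0(H)^{\an}$. Using GAGA, we obtain an exact sequence
\begin{equation}\label{obstruct}
\Ext^1(F,H) \rightarrow \HH^0(M, E^1(H)) \rightarrow \HH^2(M, E^0(H)),
\end{equation}
natural in $H$.

Let $u: V \rightarrow M$ be \'etale with $V$ affine, and let $v \in V$ lie over $s$. The sheaf $Q = u_{\ast} \cO_V$ is flat, and is the filtered union of its coherent subsheaves $Q_{\alpha}$. Set $F'_{\alpha} = F' \otimes \pi^{\ast} Q_{\alpha}^{\an}$. For $i = 0,1$, the natural maps $E^i(F') \otimes Q_{\alpha} \rightarrow E^i(F'_{\alpha})$ induce an isomorphism
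$$ u_{\ast} u^{\ast} E^i(F') = E^i(F') \otimes Q \simeq \varinjlim E^i(F'_{\alpha}).$$
To see this, tensor with $A_t$ for an arbitrary $t \in \cM$, and resolve $F_t$ by vector bundles $P_{\bullet}$. The right side becomes the cohomology of $\Hom(P_{\bullet}, F'_t) \otimes Q$, which agrees with the left side because $Q$ is flat.

Cohomology on $M$ commutes with filtered colimits, and $u$ and $V$ are affine. Hence
$$ \varinjlim \HH^0(M, E^1(F'_{\alpha})) = \Gamma(V, E^1(F')), \qquad \varinjlim \HH^2(M, E^0(F'_{\alpha})) = 0.$$
By (\ref{obstruct}), every $\eta \in \Gamma(V, E^1(F'))$ is represented by an extension of $F$ by some $F'_{\alpha}$, defined on the whole of $\cX$. The local section of $V^{\an} \rightarrow \cM$ through $v$ gives a map $Q \otimes A_s \rightarrow A_s$, and thus a map $\epsilon: (F'_{\alpha})_s \rightarrow F'_s$. Pushing out our extension along $\epsilon$ recovers the germ $\eta_v \in \Ext^1(F_s,F'_s)$.

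Such germs generate $\Ext^1(F_s,F'_s)$ over $A_s$, so $\xi = \sum a_j (\eta_j)_v$ for some $a_j \in A_s$. Let $H$ be the fiber product over $F$ of global extensions representing the $\eta_j$. Then $N$ is the pushout of $H_s$ along $\sum a_j \epsilon$, so it is a quotient of $H_s \oplus F'_s$.
\end{proof}

\begin{lemma}\label{union}
Let $I$ and $J$ be coherent ideals with $IJ = 0$. If the closed substacks which they define have enough coherent sheaves, then so does $\cX$.
\end{lemma}

\begin{proof}
Let $P \in \cC_s$ be a vector bundle. Then $P/IP$ and $P/JP$ are summands of global objects. So is $IP \simeq I \otimes P \simeq I \otimes (P/JP)$. Apply Lemma \ref{ext}.
\end{proof}

\begin{lemma}\label{generic}
Suppose that $\cX$ is integral and that its strict closed substacks have enough coherent sheaves. Suppose also that some $F \in \Coh_{\cX}$ is a faithful vector bundle over a dense open subspace $M^{\circ} \subseteq M$. Then $\cX$ has enough coherent sheaves.
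\end{lemma}

\begin{proof}
Let $P$ be a vector bundle defined over a neighborhood of $s$. Put $T_k = \bigoplus_{i+j \leq k} F^{\otimes i} \otimes (F^{\vee})^{\otimes j}$, and let $\mathfrak{a}_k$ be the image of the composition map
$$ \pi_{\ast}\sHom(T_k,P) \otimes \pi_{\ast}\sHom(P,T_k) \rightarrow \pi_{\ast}\sHom(P,P).$$
The $\mathfrak{a}_k$ form an increasing chain of coherent subsheaves, which is stationary on a neighborhood of $s$. At a point over $M^{\circ}$, the germ of $P$ is a summand of a sum of copies of some $T_k$, because $F$ is faithful there. So for large $k$, the quotient $\pi_{\ast}\sHom(P,P)/\mathfrak{a}_k$ is supported, near $s$, on the complement of $M^{\circ}$.

Choose an affine \'etale neighborhood $V$ of $s$, and a nonzerodivisor $f \in \cO(V)$ which vanishes on the inverse image of $M \setminus M^{\circ}$. By the Nullstellensatz, after replacing $f$ by a power we can find a global object $T$ of $\cC_s$ and maps
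$$ P \stackrel{a}{\rightarrow} T \stackrel{b}{\rightarrow} P, \qquad ba = f.$$
The zero locus of $f$ has nowhere dense image in $M$, so some nonzero ideal of $\cO_M$ pulls back into $(f^2)$. Thus $P/f^2P$ is a germ on a strict closed substack of $\cX$, and is a quotient of a global object.

Let $N$ be the cokernel of $(a, -f^2): P \rightarrow T \oplus P$. Since $f$ acts injectively on $P$ (Remark \ref{integral}), $N$ is an extension of $P/f^2P$ by $T$. By Lemma \ref{ext}, it is a quotient of a global object. Finally, the surjection $(fb, 1): T \oplus P \rightarrow P$ factors through $N$.
\end{proof}

\section{Infinitesimal Neighborhoods}\label{thick}

Lemma \ref{generic} asks for a vector bundle along the whole of the general fiber of $\pi$. This is difficult to produce when the general point of $\cX$ is not closed. In that case we algebraize $\cX$ directly.

\begin{lemma}\label{formal}
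Suppose that $\cX$ is integral, and let $I$ be a coherent ideal with $\pi_{\ast} I = 0$. If the closed substack $\cX_n$ defined by $I^n$ is algebraic for every $n \geq 1$, then $\cX$ is algebraic.
\end{lemma}

\begin{proof}
Note that each $\cX_n$ has good moduli space $\cM$ and contains every closed point of $\cX$. We first prove:
\begin{itemize}
\item[$(\ast)$] Let $P$ be a vector bundle in $\cC_s$. Then $\pi_{\ast}(I^nP)_s = 0$ for $n \gg 0$.
\end{itemize}
Using Lemma \ref{local}, regard $I$ and $P$ as equivariant $B$-modules. Let $K$ be the localization of the reduced ring $A_s$ at a minimal prime; it is a field. Put $N = \bigcap I_K^n P_K$. By Krull's theorem $I_K N = N$, so $I_K$ and the annihilator of $N$ generate the unit ideal of $B_K$. Both ideals are $G$-stable and $I_K^G = 0$. Taking invariants, we see that $1$ annihilates $N$. Thus the finite dimensional $K$-vector spaces $(I_K^nP_K)^G$ have zero intersection, and so vanish for large $n$. There are finitely many minimal primes, and $(I^nP)^G \subseteq P^G$ is torsion-free by Remark \ref{integral}. This proves $(\ast)$.

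Let $V \rightarrow M$ be \'etale with $V$ affine. We draw two consequences of $(\ast)$.
\begin{enumerate}
\item If $P$ is a vector bundle on $\cX_V$, then $\pi_{\ast}(I^nP) = 0$ on all of $V^{\an}$ for $n \gg 0$. Indeed, this sheaf is torsion-free, so its support is a union of irreducible components. It suffices to apply $(\ast)$ at one point of each of the finitely many components.
\item Every compatible system of vector bundles $\cE_n$ on the stacks $(\cX_n)_V$ comes from a vector bundle on $\cX_V$. Indeed, by $(\ast)$ the system $\pi_{\ast}\sHom(P, P'/I^nP')$ is locally eventually constant, with value $\pi_{\ast}\sHom(P,P')$, for any vector bundles $P$ and $P'$. So passage to compatible systems is fully faithful over every open subset of $V^{\an}$, and the assertion is local. Choose a chart with $\Omega$ Stein on which $\cE_1 \simeq \cO \otimes \rho$. By exactness of $\pi_{\ast}$ and Cartan's Theorem B, this isomorphism lifts successively to isomorphisms $\cE_n \simeq \cO \otimes \rho$ over the same $\Omega$.
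\end{enumerate}

By Lemma \ref{gaga}, the algebraizations of the $\cX_n$ form a sequence of square-zero thickenings $X_1 \subseteq X_2 \subseteq \cdots$ over $M$. By Example \ref{algchart}, there is an affine \'etale cover $V \rightarrow M$ and a faithful vector bundle $E_1$ of constant rank $r$ on $(X_1)_V$. Coherent sheaves on $(X_1)_V$ have no higher cohomology, so $E_1$ lifts to a compatible system of vector bundles $E_n$ on $(X_n)_V$. By $(2)$, the $E_n^{\an}$ come from a vector bundle $\cE$ on $\cX_V$. It is faithful at the closed points, and hence everywhere by Lemma \ref{local}. We will apply Lemma \ref{recognize} to $\cE$.

Consider the $(k+1)$-fold fiber power over $X_n$ of the frame bundle of $E_n$. It is an algebraic space, and it is affine over $(X_n)_{V_k}$, so it is an affine scheme $\Spec B_{k,n}$ by Serre's criterion. For an irreducible representation $\sigma$ of $\GL_r^{k+1}$, the corresponding isotypic component of $B_{k,n}$ has analytification
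$$ \sigma^{\vee} \otimes \pi_{\ast}\bigl( \sigma(\cU_k)/I^n \sigma(\cU_k) \bigr).$$
By $(1)$, for large $n$ this equals $\sigma^{\vee} \otimes \pi_{\ast}\sigma(\cU_k)$. So each isotypic component of the inverse system $\{B_{k,n}\}_n$ is eventually constant. Let $B_k$ be the direct sum of the stable values. This is the subring of $\GL_r^{k+1}$-finite vectors in $\varprojlim_n B_{k,n}$. The $B_k$ therefore form a cosimplicial algebra, and its analytification is $\cB(\cU_{\bullet})$.

It remains to check finite generation. Choose a finitely generated $\GL_r^{k+1}$-stable subalgebra $B' \subseteq B_k$ which surjects onto $B_{k,2}$. The kernel of $B_{k,n} \rightarrow B_{k,1}$ is nilpotent, and its square is the kernel of $B_{k,n} \rightarrow B_{k,2}$. Hence $B'$ surjects onto every $B_{k,n}$. It then contains every isotypic component of $B_k$, so $B' = B_k$.
\end{proof}

\section{Generic Stabilizers}\label{finite}

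We now consider the stacks for which Lemma \ref{formal} gives no information. Call $\cX$ {\it minimal} if it is integral and no strict closed substack surjects onto $\cM$. In this case, any strict closed substack can be avoided by passing to a dense open subspace of $M$. In particular, every coherent sheaf is a vector bundle over such a subspace.

Let $\mathfrak{l}_{\cX}$ be the conormal sheaf of the identity section of the inertia stack of $\cX$. In a chart it is the cokernel of $\Omega^1_W \rightarrow \cO_W \otimes \Lie(G)^{\vee}$. Its fiber at $x$ is the coadjoint representation of $\Aut(x)$.

\begin{lemma}\label{product}
If $\cX$ is minimal, there is a dense open subspace $M^{\circ} \subseteq M$ such that every sufficiently small chart at a point of $M^{\circ}$ has $W \simeq \Omega$, and so is isomorphic to $\Omega \times BG$.
\end{lemma}

\begin{proof}
Choose $M^{\circ}$ over which $\pi$ is smooth and $\mathfrak{l}_{\cX}$ is a vector bundle. In a small chart at $s \in M^{\circ}$, all stabilizers have the same dimension as $G$. Since $W$ is reduced, $G$ acts through a finite quotient. The origin lies in the closure of each orbit over $s$, so it is the only point of $W$ over $s$. The smooth map $W \rightarrow \Omega$ is therefore an open immersion on some $G$-stable neighborhood of $0$. Now apply (Q3).
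\end{proof}

By Lemma \ref{local}, a vector bundle on $\Omega \times BG$ is locally of the form $\cO \otimes \rho$. Dense open subspaces of $M$ have connected analytification. So for a vector bundle defined over a dense open subspace of $M^{\circ}$, the kernel of the action of $\Aut(x)$ on the fiber at $x$ is independent of $x$, up to isomorphism. Applying this to a coherent sheaf $F$ where it is locally free, we obtain a group which we call the {\it generic kernel} of $F$.

\begin{lemma}\label{kernel}
Suppose that $\cX$ is minimal. If some coherent sheaf $F$ has finite generic kernel, then some coherent sheaf has trivial generic kernel.
\end{lemma}

\begin{proof}
Let $K$ be the generic kernel of $F$. Shrink $M^{\circ}$ so that it is a smooth affine scheme over which $F$ is a vector bundle, say of rank $r$ (possibly zero). Let $\cT$ be the frame bundle of $F$ over $M^{\circ}$. Regard $F$ as an object of $\cC(M^{\circ})$, and put $T = \Spec B(F)$. By Lemma \ref{fg}, $T$ is of finite type. In a chart $\Omega \times BG$, the natural map $\cT \rightarrow T^{\an}$ is
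$$ \Omega \times [\GL_r/G] \rightarrow \Omega \times \GL_r/(G/K).$$
Thus $T$ is smooth and connected, and $\cT$ is a gerbe over $T^{\an}$ whose band is locally the finite group $K$.

This gerbe has a section over the analytification of some nonempty \'etale $T$-scheme $T'$. Indeed, the band becomes constant on a finite covering space, which is algebraic by the Riemann existence theorem. Gerbes with constant band $K$ are classified by $\HH^2$ with coefficients in the center of $K$ \cite[IV.3.3]{Giraud}. This group agrees with \'etale cohomology \cite[XI.4.4]{SGA4}, so each of its classes vanishes \'etale locally. We may assume that $T'$ is finite \'etale over the open set $T_h$ where a nonzero function $h \in B(F)$ is invertible. Let $\cT_h$ be the part of $\cT$ over $T_h$. Our section is a finite \'etale covering
$$ {T'}^{\an} \rightarrow \cT_h$$
by a complex manifold.

Next we compactify $\cT_h$ over $\cX$. Let $F' = (F \oplus F^{\vee})^r$, and let
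$$\cP = \Projan \Sym(F' \oplus \cO t) \rightarrow \cX.$$
For local sections $m$ of $F$ and $\lambda$ of $F^{\vee}$, write $m_i$ and $\lambda_i$ for their copies in the $i$th summand of $F'$. The equations $\sum_i m_i \lambda_i = \lambda(m) t^2$ define a closed substack $\overline{\cT} \subseteq \cP$. Its part over $M^{\circ}$ where $t \neq 0$ parametrizes pairs of dual bases, and so is $\cT$. As in the proof of Lemma \ref{fg}, for some $d$ the function $h$ comes from a section over $M^{\circ}$ of $[\cO, \Sym^d(F' \oplus \cO t)]$. The subsheaf generated by this section extends to a coherent subsheaf on $M$, which cuts out a closed substack of $\cP$. It follows that $\cT_h$ is the complement of a closed analytic substack of $\overline{\cT}$.

Let $\cT^{\nu}$ be the normalization of the closure of $\cT_h$ in $\overline{\cT}$. By the theorem of Grauert and Remmert \cite[XII.5.4]{SGA1}, a finite \'etale covering of the complement of a nowhere dense analytic subset of a normal space extends uniquely to a finite normal covering. Uniqueness makes this compatible with smooth base change, so it applies to stacks. We obtain a finite map $\cT' \rightarrow \cT^{\nu}$, with ${T'}^{\an}$ open in $\cT'$. The composite $g: \cT' \rightarrow \cX$ is representable and proper, and the pullback of $\cO(1)$ from $\cP$ is relatively ample. In particular, the sheaves $F_k = g_{\ast} \cO(k)$ are coherent.

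The map ${T'}^{\an} \rightarrow \cX$ is smooth, so its image is open. By Baire's theorem, this image contains a point $x$ at which all the $F_k$ are locally free. For large $k$, the map $F_k(x) \rightarrow \HH^0(\cT'_x, \cO(k))$ is surjective, and these sections embed the fiber $\cT'_x$ equivariantly in a projective space. The group $\Aut(x)$ acts freely on the nonempty part of $\cT'_x$ lying over ${T'}^{\an}$, because ${T'}^{\an}$ has trivial stabilizers. It therefore acts faithfully on $F_k(x)$.
\end{proof}

\section{The Proof of Theorem \ref{main}}\label{final}

We can now assemble the preceding results.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $(a)$ and $(b)$ hold, and let $F$ be as in $(b)$. By Artin's theorem, $\cM = M^{\an}$ for a proper algebraic space $M$. By Theorem \ref{enough}, it suffices to show that $\cX$ has enough coherent sheaves. Suppose that it does not. By Remark \ref{acc}, there is a closed substack $\cY \subseteq \cX$ which does not have enough coherent sheaves, although all of its strict closed substacks do. Lemma \ref{union} shows that $\cY$ is integral. Let $\cN \subseteq \cM$ be its good moduli space.

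Suppose that a strict closed substack of $\cY$, with ideal $J$, surjects onto $\cN$. Then $\pi_{\ast}J = 0$, since $\cN$ is reduced. Each $J^n$ is nonzero, so the substack which it defines has enough coherent sheaves and is algebraic by Theorem \ref{enough}. By Lemma \ref{formal}, $\cY$ is algebraic. The other implication of Theorem \ref{enough} now gives a contradiction. Hence $\cY$ is minimal.

Let $I$ be the ideal of $\cY$ in $\cX$. We claim that the sheaf
$$ F_1 = F|_{\cY} \oplus I/I^2 \oplus \mathfrak{l}_{\cY}$$
has finite generic kernel. Choose $s \in \cN$ in the open set of Lemma \ref{product}, such that $F_1$ is a vector bundle near $s$. Let $[W/G]$ be a chart for the ambient stack $\cX$ at $s$, and let $B$ be the ring of Lemma \ref{local}. Let $K^0$ be the identity component of the kernel of the action of $G$ on $F_1(x_s)$. It acts trivially on $\Lie(G)$, so it is central in the identity component of the reductive group $G$. Thus $K^0$ is a normal torus of $G$.

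The group $K^0$ acts trivially on $B/I$ by Lemma \ref{product}, and on $I(x_s)$ by definition. By Lemma \ref{local}, $I^j/I^{j+1}$ is a quotient of $(B/I) \otimes I(x_s)^{\otimes j}$. By complete reducibility, $K^0$ acts trivially on every $B/I^j$. The ideal $N = \bigcap I^j$ satisfies $IN = N$, so $N(x_s) = 0$ and hence $N = 0$. It follows that $K^0$ acts trivially on $B$. The linear functions on $L$ restrict to elements of $B$, so after shrinking the chart $K^0$ acts trivially on $W$. After shrinking again, $F$ is a quotient of $\cO \otimes F(x_s)$.

We have found a neighborhood $\Omega$ of $s$ in $\cM$ such that, for every point $x$ of $\cX$ over $\Omega$, the group $K^0$ is a normal torus of $\Aut(x)$ which acts trivially on $F(x)$. Condition $(b)$ forces $K^0$ to be trivial, which proves the claim. By Lemma \ref{kernel}, some coherent sheaf on $\cY$ has trivial generic kernel. By Lemma \ref{generic}, $\cY$ has enough coherent sheaves. This contradiction shows that $\cX$ is the analytification of a geometric stack with good moduli space $M$.

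Conversely, suppose that $\cX = X^{\an}$ with $X$ geometric. We do not assume that $X$ has a good moduli space. Since its stabilizers are affine, $X$ is stratified by quotients of algebraic spaces by linear algebraic groups \cite[Proposition 3.5.9]{Kresch}. So each irreducible component of $X_{\mathrm{red}}$ has a dense open substack carrying a faithful vector bundle. Extending these bundles to coherent sheaves and taking their sum, we obtain $(b)$.

To prove $(a)$, let $\cN$ be a reduced irreducible component of $\cM$. Choose a closed substack $Y \subseteq X$ which is minimal among those with $\pi(Y^{\an}) \supseteq \cN$. Then $Y$ is reduced and irreducible, so $Y^{\an}$ has good moduli space $\cN$. Some dense open substack $Y^{\circ} \subseteq Y$ is a gerbe over an affine variety $T$. By the choice of $Y$, the complement of $Y^{\circ}$ has nowhere dense image in $\cN$. The map $(Y^{\circ})^{\an} \rightarrow \cN$ factors through $T^{\an}$, so $\dim T \geq \dim \cN$.

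Any $f \in \cO(T)$ extends to a homomorphism $J \rightarrow \cO_Y$ for some nonzero coherent ideal $J$. Again by the choice of $Y$, the ideal $\pi_{\ast}J^{\an} \subseteq \cO_{\cN}$ is nonzero. The induced map $\pi_{\ast}J^{\an} \rightarrow \cO_{\cN}$ is a meromorphic function on $\cN$ which pulls back to $f$. Thus $\cO(T)$ embeds in the field of meromorphic functions on $\cN$, and $\cN$ is Moishezon.

Finally, since $(a)$ and $(b)$ hold, the first part of the proof provides a geometric stack $X'$ with a proper good moduli space and an equivalence ${X'}^{\an} \simeq X^{\an}$. By Lemma \ref{gaga}, this comes from a map $X' \rightarrow X$, which is unique up to unique isomorphism. That map is representable, \'etale, and bijective on complex points and their stabilizers, since its analytification is. It is therefore an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dm}]
A proper Deligne-Mumford stack is geometric, so the functor is fully faithful by \cite[Theorem 1.1]{Lurie}. Let $\cX$ be a proper analytic Deligne-Mumford stack with Moishezon coarse space. By Example \ref{dmchart}, Theorem \ref{main} applies with $F=0$. The resulting stack $X$ has finite stabilizers and a proper good moduli space $M$. By Example \ref{algchart}, it is \'etale locally on $M$ the quotient of an affine scheme by a finite group. Hence it is a proper Deligne-Mumford stack.
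\end{proof}

\begin{proof}[Proof of Corollary \ref{gerbes}]
A $\Gm$-gerbe on $M$ is a geometric stack with good moduli space $M$, and it is trivial exactly when it carries a line bundle of weight one. The same criterion holds analytically, so injectivity follows from Lemma \ref{gaga}. Algebraic classes become torsion on $\widetilde{M}$, because $\widetilde{M}$ is smooth.

Conversely, let $\cX \rightarrow M^{\an}$ be a $\C^{\times}$-gerbe whose pullback $\widetilde{\cX}$ to $\widetilde{M}^{\an}$ has torsion class. This class comes from $\HH^2(\widetilde{M}^{\an}, \mu_n) = \HH^2_{\text{\rm \'et}}(\widetilde{M}, \mu_n)$ for some $n$. So $\widetilde{\cX}$ is algebraic, and it carries a coherent sheaf of weight one with full support. Its direct image on $\cX$ is coherent of weight one with full support, and so satisfies $(b)$. By Theorem \ref{main}, $\cX = X^{\an}$ for a stack $X$ with good moduli space $M$.

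In a local presentation $X_V = [\Spec R/\Gm]$ as in Example \ref{algchart}, with $V$ connected, the components of $R$ of nonzero weight vanish, since they vanish analytically. Thus $X$ is a gerbe over $M$ banded by a form of $\Gm$. The isomorphisms of this form with $\Gm$ constitute an \'etale double cover of $M$. The banding of $\cX$ is an analytic section of this cover, and is algebraic by GAGA. So $X$ is a $\Gm$-gerbe whose class maps to that of $\cX$.
\end{proof}

\begin{remark}
Theorem \ref{main} and Example \ref{algchart} also give an analytic criterion for the existence of moduli spaces: a geometric stack has a proper good moduli space if and only if its analytification has a compact one.
\end{remark}

\begin{remark}
Condition $(b)$ can fail even when $\cM$ is a smooth projective curve. Take a family of groups $(\C^{\times})^2$ over an elliptic curve whose monodromy contains a hyperbolic element of $\GL_2(\Z)$, and let $\cX$ be its classifying stack. The weights of a coherent sheaf at a general point form a finite, monodromy-invariant subset of $\Z^2$. They are therefore all zero.
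\end{remark}

\begin{remark}
The uniqueness in Theorem \ref{main} holds only among geometric stacks. As Serre observed, the universal vector extension of an elliptic curve is analytically isomorphic to $(\C^{\times})^2$. Its classifying stack thus has the same analytification as $B\Gm^2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alper} J. Alper, {\it Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013), 2349--2402.

\bibitem{AHR} J. Alper, J. Hall and D. Rydh, {\it A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020), 675--738.

\bibitem{Artin} M. Artin, {\it Algebraization of formal moduli II: Existence of modifications}, Ann. of Math. 91 (1970), 88--135.

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, {\it Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

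\bibitem{GZB} A. Geraschenko and D. Zureick-Brown, {\it Formal GAGA for good moduli spaces}, arXiv:1208.2882.

\bibitem{Giraud} J. Giraud, {\it Cohomologie non ab\'elienne}, Springer, 1971.

\bibitem{Greb} D. Greb, {\it Projectivity of analytic Hilbert and K\"ahler quotients}, arXiv:0805.3973.

\bibitem{SGA1} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Hall} J. Hall, {\it Generalizing the GAGA principle}, arXiv:1101.5123.

\bibitem{HR} J. Hall and D. Rydh, {\it Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019), 1633--1675.

\bibitem{Kresch} A. Kresch, {\it Cycle groups for Artin stacks}, Invent. Math. 138 (1999), 495--536.

\bibitem{Lurie} J. Lurie, {\it Tannaka duality for geometric stacks}, arXiv:math/0412266.

\bibitem{Neeman} A. Neeman, {\it Analytic questions in geometric invariant theory}, in Invariant Theory (Denton, 1986), Contemp. Math. 88 (1989), 11--23.

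\bibitem{Porta} M. Porta, {\it Derived complex analytic geometry I: GAGA theorems}, arXiv:1506.09042.

\bibitem{PY} M. Porta and T. Y. Yu, {\it Higher analytic stacks and GAGA theorems}, Adv. Math. 302 (2016), 351--409.

\bibitem{Roberts} M. Roberts, {\it A note on coherent $G$-sheaves}, Math. Ann. 275 (1986), 573--582.

\bibitem{Schroer} S. Schr\"oer, {\it Topological methods for complex-analytic Brauer groups}, arXiv:math/0405223.

\bibitem{Snow} D. Snow, {\it Reductive group actions on Stein spaces}, Math. Ann. 259 (1982), 79--97.

\bibitem{Toen} B. To\"en, {\it $K$-th\'eorie et cohomologie des champs alg\'ebriques: th\'eor\`emes de Riemann-Roch, $\mathcal{D}$-modules et th\'eor\`emes ``GAGA''}, thesis, Toulouse, 1999, arXiv:math/9908097.

\bibitem{Totaro} B. Totaro, {\it The resolution property for schemes and stacks}, J. Reine Angew. Math. 577 (2004), 1--22.

\end{thebibliography}

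\end{document}
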